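# The Gaussian free field for elliptic lozenge tilings and their general-β deformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the limit shape and prove Gaussian free field fluctuations for lozenge tilings of trapezoids with the elliptic weights of Borodin, Gorin and Rains. The fluctuation theorem holds for every β>0, for time-dependent parameters, for arbitrary initial data and for smooth test functions. It extends the theorem of Gorin and Huang on $(q,\kappa)$-distributed tilings.

## 1. Known results and what is new

Gorin and Huang [GH] study particle chains with a parameter $\theta=\beta/2$. They prove a one-step Gaussian expansion under a non-criticality assumption that must be checked model by model [GH, Assumption 4.4, Theorem 4.5]. Their main limit theorem [GH, Theorems 1.11 and 6.15] gives Gaussian free field (GFF) fluctuations for $(q,\kappa)$-tilings of trapezoids. It requires $\theta=1$, real or imaginary parameters, and analytic test functions of a special form.

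The closest other results are as follows.

- Duits, Duse and Liu [DDL] treat $(q,\kappa)$-tilings of hexagons by orthogonal polynomials. Their analysis includes trigonometric weights and non-analytic test functions.
- For uniform weights, the GFF is known for trapezoids [P], for gluings of trapezoids [BGG], and for a general class of simply connected polygons [H2].
- For general $\theta$, the GFF is known for particular processes of Jack and Macdonald type [A, BG, DK, H1]. Huang, Xu and Xu [HXX] prove mesoscopic one-step estimates and edge limits for the chains of [GH].
- The $(q,\kappa)$-weights are a degeneration of the elliptic weights of [BGR, S]. Betea [B] connected these to Rains's difference operators [R] and left their asymptotics open. I know of no previous computation of their limit shape or fluctuations, even for a hexagon.

This paper proves the following.

1. The limit shape and GFF fluctuations for **elliptic weights** on trapezoids, with an explicit solution of the elliptic complex Burgers equation. The trigonometric case omitted in [GH] is included.
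2. The same results for **every $\theta>0$**. The fluctuation theorem also allows arbitrary continuous time dependence of the parameters.
3. Convergence for **all sufficiently smooth test functions**.

Non-criticality is derived from explicit conditions on the parameters. For $q\ne1$ and $\kappa\neq0,\infty$, the GFF theorem of [GH] is a special case. Their conjecture for arbitrary domains is not addressed here.

Summing martingale increments along complex characteristics follows [H1, GH]. The one-step analysis is different. An exact duality gives concentration, concentration gives non-criticality, and positivity of a variance gives stability of the characteristics. The final covariance is an instance of Hadamard's variational formula, as in [HN]. The projective geometry in Section 6 is suggested by [OR].

## 2. The model and the theorems

Let $[z]$ be one of the functions
$$z,\qquad \sin z,\qquad \sinh z\prod_{j\ge1}(1-\mathsf p^je^{2z})(1-\mathsf p^je^{-2z})\quad(-1<\mathsf p<1).$$
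Let $\Lambda$ be its zero set and $\zeta$ its logarithmic derivative, and write $[u\pm v]=[u+v][u-v]$. Put $\mathbb A=\{0\}$ in the first two cases and $\mathbb A=\frac\pi2\mathbb Z$ in the third. On each horizontal line with imaginary part in $\mathbb A$, the function $[z]$ is real or purely imaginary.

Fix a line $\ell=\mathbb R+iy_0$ with $2y_0\in\mathbb A$, ordered by real part. The quotient of $\mathbb C/\Lambda$ by $z\mapsto-z$ is a Riemann sphere, after adding $z=\infty$ if $\Lambda$ has rank less than two. The reflection $z^*=\bar z+2iy_0$ descends to this sphere. Choose a coordinate $w=b(z)$ in which it becomes $w^*=1/\bar w$. If $b(d)=\infty$, then
$$b(z)-b(z')=\mathrm{const}\cdot\frac{[z\pm z']}{[z\pm d][z'\pm d]}.\tag{1}$$
We regard even $\Lambda$-periodic functions of $z$ as functions of $w$. The unit disc is $\mathbb D$.

**The chain.** Fix $\theta>0$, let $\varepsilon\to0$, and put $\delta=\theta\varepsilon$. A configuration consists of points $x_1>\dots>x_n$ of $\ell$ with $x_i-x_{i+1}\in\delta+\varepsilon\mathbb Z_{\ge0}$. The initial configuration is deterministic. In a time step $\varepsilon$, the configuration $x$ moves to $x+\varepsilon\sigma/2$, where $\sigma\in\{\pm1\}^n$. With $\xi_i=\sigma_ix_i$,
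$$\mathbb P(\sigma\mid x)\ \propto\ \prod_iA_a(\xi_i)\prod_{i<j}\frac{[\xi_i+\xi_j+\delta]}{[\xi_i+\xi_j]},\qquad A_a(x)=\frac{\prod_{j=1}^4[x+a_j]}{[2x]}.\tag{2}$$
The parameters may depend on time and on $\varepsilon$. They satisfy
$$a_1+a_2+a_3+a_4+(n-1)\delta=0,\qquad y_0+\operatorname{Im}a_j\in\mathbb A.\tag{3}$$
Thus $|b(a_j)|=1$. Put $c=b(a_4)$. Moves that violate the spacing condition have weight zero.

We also allow the **two-parameter case**. Here $[z]$ is $\sinh z$ or $\sin z$, every factor or term involving $a_3$ or $a_4$ is omitted, the first condition in (3) is dropped, and $c=b(\infty)$.

On a time interval $[0,T_0]$ we assume the following.

- **(A1)** Formula (2) defines a probability distribution at every reachable configuration. The parameters converge uniformly to continuous functions $a_j(t)$. The measure giving mass $\delta$ to each initial particle converges weakly to $\rho_0$, of mass $\nu>0$.
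- **(A2)** Uniformly, all particles at time $t$ lie within $o(1)$ of a compact segment $J_t\subset\ell$ depending continuously on $t$. On $J_t$ we have $[2x][x\pm a_4(t)]\ne0$.
- **(A3)** $\prod_{j\le3}[a_j(t)+a_4(t)]\ne0$. In the two-parameter case we require instead $[a_1(t)+a_2(t)+\nu]\neq0$.

By (A2), $b$ maps $J_t$ diffeomorphically onto an arc of the unit circle that avoids $c$. Replacing $b$ by $1/b$ if necessary, we assume that the upper side of $J_t$ maps into $\mathbb D$.

For a family of measures $\rho_t$ of mass $\nu$ on $J_t$, define
$$M_t(z)=\int\big(\zeta(z-s)+\zeta(z+s)\big)\rho_t(ds),\qquad \varphi_t(z)=\frac{\prod_j[z-a_j(t)]}{[2z]}\,e^{-M_t(z)/2},$$
$$r_t=\varphi_t(z)+\varphi_t(-z),\qquad f_t=\frac{\varphi_t(z)}{\varphi_t(-z)},\qquad V_t=\frac{f_t-1}{2(f_t+1)},\qquad v_t(b(z))=b'(z)V_t(z).\tag{4}$$
The height function is $H_x(s)=\#\{i:x_i\le s\}$. Put
$$h_t=\sqrt{\pi\theta}\,\big(H_{x(t)}-\mathbb EH_{x(t)}\big),$$
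with $t$ rounded down to $\varepsilon\mathbb Z$. The covariance of the GFF in $\mathbb D$ is
$$G(w,w')=-\frac1{2\pi}\log\left|\frac{w-w'}{1-w\bar w'}\right|,$$
extended by zero when an argument lies on the circle.

**Theorem 1.** *Assume (A1)–(A3).*

*(a) The empirical measures converge in probability, uniformly in time, to densities $0\le\rho_t\le1$. They form the unique weakly continuous family of mass $\nu$ on $J_t$, starting from $\rho_0$, for which $r_t$ has no zeros off $b(J_t)$ and*
$$\partial_tM_t=-\partial_z\log r_t.\tag{5}$$

*(b) The equations $\partial_s\Omega_{s,t}=-v_s(\Omega_{s,t})$ and $\Omega_{t,t}=\mathrm{id}$ define univalent maps $\Omega_{s,t}:\mathbb D\to\mathbb D$ for $0\le s\le t$. Hence*
$$\Omega(t,x)=\lim_{y\downarrow0}\Omega_{0,t}(b(x+iy))$$
*exists for almost every $x\in J_t$.*

*(c) There is $K_0<\infty$ such that the variables $\int h_tF\,dx$, for $t\le T_0$ and real $F\in C^{K_0}(\ell)$, converge jointly in distribution and in moments to a centered Gaussian family. Its covariance is*
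$$\int_{J_s}\int_{J_t}G\big(\Omega(s,x),\Omega(t,y)\big)\,F(x)\tilde F(y)\,dy\,dx.$$
*The same holds after integration in time, for $C^{K_0}$ test functions of $(t,x)$.*

**The polygon model.** Take
$$a_j(t)=a_j(0)+t/2\quad(j\le3),\qquad a_4(t)=a_4(0)-3t/2.$$
Call $a_2(t)$ and $-a_1(t)$ the lower and upper walls. Require initially that $x_n-a_2$ and $-a_1-x_1$ lie in $\varepsilon\mathbb Z_{\ge0}$. The chain runs until time $-a_1(0)-a_2(0)-(n-1)\delta$, when the particles are densely packed between the walls.

Assume that the parameters and initial measures converge, and that the terminal time tends to $T>0$. Let $[l,u]$ be a segment between the limiting initial walls that contains the initial particles up to $o(1)$. Let $J_t$ be the sections of the convex polygon
$$\mathsf H=\{(t,x):\ 0\le t\le T,\ \ x+t/2\in[l,-a_1(0)],\ \ x-t/2\in[a_2(0),u]\}.$$

Define the liquid region $\mathcal L$ as the set of $(t,x)\in\mathsf H$ with $0<t<T$ at which $f_t(x+i0)$ exists, is finite and is not real. By the Plemelj formula, $\arg f_t(x+i0)\equiv\pi\rho_t(x)\pmod\pi$ almost everywhere. So each section of $\mathcal L$ agrees almost everywhere with $\{0<\rho_t<1\}$.

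**Theorem 2.** *In the polygon model, suppose that $[2x][x\pm a_4(t)]\neq0$ on $\mathsf H$.*

*(a) For every $\theta>0$ and $T_0<T$, conditions (A1)–(A3) hold. For $\theta=1$, the trajectories form the random lozenge tiling in which a horizontal lozenge centered at the vacant site $(t,y)$ has the elliptic weight*
$$\mathsf w(t,y)=\frac{[2y]}{[y\pm a_4(t)]\,[y\pm(a_4(t)+\varepsilon)]}.\tag{6}$$

*(b) Suppose that $(t,z)$ and $(t+s,z')$, $s\neq0$, lie on one characteristic $\dot z=-V_t(z)$ in $b^{-1}(\mathbb D)$. Then, with $a=a_4(t)$,*
$$f_t(z)=-\frac{[(z+s/2)\pm z']}{[(z-s/2)\pm z']}\cdot\frac{[z+a-s]\,[z-a]}{[z-a+s]\,[z+a]}.\tag{7}$$

*(c) Suppose that the hole density $1-\rho_0$ between the walls is not the indicator of a single interval. Then $\mathcal L$ is open, and $\Omega:\mathcal L\to\mathbb D$ is a real-analytic diffeomorphism satisfying $\partial_t\Omega=V\partial_x\Omega$. For each $t<T$, we have $|\Omega(t,x)|=1$ for almost every $x\in J_t$ with $(t,x)\notin\mathcal L$. Hence $h$ converges to the pullback of the GFF by $\Omega$ on $\mathcal L$, and to zero elsewhere.*

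Formula (7) determines the limit shape. With $t=0$ it is a linear equation for $b(z')$, which gives $\Omega_{0,s}^{-1}$ in terms of the initial data. With $s=-t$ it then gives the slope $f_t$.

Initial data made of finitely many packed blocks give the polygons of [GH], including hexagons. In the two-parameter case, (6) becomes $[2y]$, the $(q,\kappa)$-weight. The real, imaginary and trigonometric cases correspond to $(\sinh,\ y_0=0)$, $(\sinh,\ y_0=\pi/4)$ and $(\sin,\ y_0=0)$.

## 3. A duality identity

For $x\in\mathbb C^n$ and $z\in\mathbb C^m$, put
$$S_a(x|z)=\sum_\sigma\prod_iA_a(\xi_i)\prod_{i<j}\frac{[\xi_i+\xi_j+\delta]}{[\xi_i+\xi_j]}\prod_{i,k}[(\xi_i-\delta/2)\pm z_k],\qquad a_j^\vee=\delta/2-a_j.$$
The next lemma is a form of the kernel identity for Rains's operator; see [R, KMN]. We include a proof.

**Lemma 3.** *If $n\ge m$ and $\sum_ja_j+(n-m-1)\delta=0$, then $S_a(x|z)=C\,S_{a^\vee}(z|x)$, with $C$ independent of $x$ and $z$. In the two-parameter case no condition on the $a_j$ is needed.*

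*Proof.* First let $\Lambda$ have rank two. The sum $S_a(x|z)$ is symmetric and even in the $x_i$, and likewise in the $z_k$. By the condition on $\sum a_j$, every term has the multipliers of $[x_i]^{2m}$ under $x_i\mapsto x_i+\Lambda$. The possible poles are simple and lie on $2x_i\in\Lambda$ and $x_i\pm x_j\in\Lambda$. The symmetries exclude them.

Thus $S_a(x|z)/[x_n\pm d]^m$ is a polynomial of degree at most $m$ in $b(x_n)$. By (1), so is $S_{a^\vee}(z|x)/[x_n\pm d]^m$. This settles the case $m=0$.

For $m\geq1$, let primes denote deletion of the last variable. At $x_n=z_m+\delta/2$, only the terms with $\sigma_n=-1$ survive, and
$$S_a(x|z)=-[\delta]\prod_j[a_j-x_n]\prod_{i<n}[x_i\pm(z_m-\delta/2)]\prod_{k<m}[(x_n+\delta/2)\pm z_k]\cdot S_a(x'|z').$$
Apply this also to $S_{a^\vee}(z|x)$, with $(-z_m,-x_n)$ in place of $(x_n,z_m)$. The prefactor is the same up to the sign $(-1)^{n+m}$. By induction, with the corresponding constant, the two sides of the lemma agree at the $2m$ points $x_n=z_k\pm\delta/2$. Since $2m>m$, they coincide.

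The constant is $\pm S_a(\tilde x|\varnothing)$ for any generic $\tilde x\in\mathbb C^{n-m}$. Therefore the identity passes to the limit $\mathsf p\to0$, and then to $\sin z$ and $z$ by scaling. For the two-parameter case, take $[z]=\sinh z$, divide by $([a_3][a_4])^n$, and let $a_4\to+\infty$ with $a_3+a_4$ fixed. Scaling by $i$ gives $\sin z$. ∎

## 4. One step of the chain

Fix a time $t$ and a reachable configuration $x$. In this section the $a_j$ are the actual parameters at that time, and $\mathbb E$ refers to the single step (2).

Let $I\subset I^+$ be the $b$-images of $J_t$ lengthened at both ends by small fixed amounts $\eta_0$ and $2\eta_0$. Let $\mathcal D(\eta)$ be the complement in the sphere of the open $\eta$-neighborhood of $I^+$, in the metric $|dw/w|$. This set is simply connected. It contains $c$, the disc $|w|\le e^{-\eta}$ and the reflection of that disc. On its boundary we use the branch $z=b^{-1}(w)$ near $J_t$.

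Throughout, $\varepsilon^{2\gamma}\le\eta\le\eta_1$ for small constants $\gamma,\eta_1>0$; fixed fractions of such $\eta$ are also allowed. The notation $O_*(X)$ means a bound $C'\eta^{-C}X$, uniform in $t,x,\varepsilon$. The factor $C'$ may depend on the order $m$ of a moment, but the exponent $C$ depends on neither $m$ nor $\gamma$. Only finitely many exponents occur. We choose $\gamma$ so small that each $\eta^{-C}$ is $O(\varepsilon^{-1/100})$.

Let $\mathcal PD$ be the Poisson integral of a function $D$ on $\ell$, transported to the circle by $b$. Put $P_x(z)=\prod_i[z\pm x_i]$. For two $n$-tuples $x,y$ on $\ell$ near $J_t$, the ratio $P_y/P_x$ is a constant times $\prod_i(w-b(y_i))/(w-b(x_i))$. Let $L_{y,x}$ be its logarithm off $I$, normalized to vanish at $c$. Comparing boundary values gives
$$\operatorname{Im}L_{y,x}=-\pi\,\mathcal P(H_y-H_x)\ \text{ on }\mathbb D,\qquad L_{y,x}(w^*)=\overline{L_{y,x}(w)}.\tag{8}$$
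In particular,
$$|wL'_{y,x}(w)|\le C\|H_y-H_x\|_\infty/\operatorname{dist}(w,I).\tag{9}$$

Put $a^{(m)}=(a_1,a_2,a_3,a_4+m\delta)$ and
$$\varphi^{(m)}(z)=A_{(a^{(m)})^\vee}(z)\,\frac{P_x(z-\delta/2)}{P_x(z)}.$$
Define $r$, $V$ and $v=v_x$ from $\varphi=\varphi^{(1)}$ as in (4), and let $\hat r=r/r(c)$. Finally, set
$$X=\mathcal P(H_{x+\varepsilon\sigma/2}-H_x),\qquad d_x=\mathbb EX,\qquad \Delta=X-d_x.$$
The symbol $\partial_v$ denotes the derivative along the vector field $v$, acting on all arguments simultaneously. The function $\partial_vG$ extends smoothly to the diagonal.

**Proposition 4.** *We have $|r(c)|\asymp1$, and $|\hat r|^{\pm1}=O_*(1)$ on $\mathcal D(\eta)$. For $|w|,|w'|\le e^{-\eta}$ the following hold.*

*(a) $v=O_*(1)$, $\ d_x=(\pi\theta)^{-1}\operatorname{Im}\log\hat r+O_*(\varepsilon)$, and $\|\Delta(w)\|_m=O_*(\varepsilon^{1/2})$ for every $m$.*

*(b) $\mathbb E\,\Delta(w)\Delta(w')=\dfrac{\varepsilon}{\pi\theta}\,\partial_vG(w,w')+O_*(\varepsilon^{3/2})$.*

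*(c) Let $y$ be reachable at the same time. Suppose that $u=\mathcal P(H_y-H_x)$ satisfies $|u|\le\varepsilon^{-1/8}$ on the disc of radius $e^{-\eta}$. Then $v_y-v_x=O_*(\varepsilon^{3/4})$ and*
$$u(w)+d_y(w)-d_x(w)=u(w+\varepsilon v_x(w))+O_*(\varepsilon^{3/2}).$$

*(d) $\operatorname{Re}(\bar wv(w))\le C_0(1-|w|^2)$, with $C_0$ independent of $\eta$.*

*Proof.* **Step 1: elementary properties.** By (3), $\varphi$ is $\Lambda$-periodic. Its poles at $2z\in\Lambda$ cancel in $r$. When $\Lambda$ has rank less than two, any terms growing at infinity also cancel, by (3). So $r$ is a rational function of $w$, with poles only at the $b(x_i)$.

On $\ell$, every factor of $\varphi$ is real or imaginary. Since the number of parameters is even, $\varphi(z)/\varphi(-z)$ is real there. Hence $\hat r$ is real on the circle, and the vector field $v$ is invariant under reflection.

Substitution gives
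$$r\big|_{z=a_4+\delta/2}=-\prod_{j\le3}[a_4+a_j]\cdot\frac{P_x(a_4+\delta)}{P_x(a_4+\delta/2)}.$$
In the two-parameter case, $r(c)=-[a_1+a_2+(n-1)\delta]$.

The particles are $\delta$-separated, so on $\partial\mathcal D(\eta)$,
$$\left|\log\frac{P_x(z\pm\delta/2)}{P_x(z)}\right|\le C\delta\sum_i\big(1+|z-x_i|^{-1}\big)\le C\log\frac1\eta.$$
Thus $\varphi(\pm z)=O_*(1)$ and $\varphi^{(m)}(\pm z)=\varphi(\pm z)+O_*(\varepsilon)$ there. The maximum principle gives $r=O_*(1)$ on $\mathcal D(\eta)$. In particular $r$ is uniformly Lipschitz near $c$, and (A3) yields $|r(c)|\asymp1$.

Put $R=\exp L_{x-\delta\sigma/2,\,x}$. The two height functions involved differ by at most one. By (9),
$$|\log R|\le C\log(1/\eta)\quad\text{on }\mathcal D(\eta).\tag{10}$$

**Step 2: concentration.** Let $Q=P_{x-\delta\sigma/2}/P_x$, so that $R=Q/Q(c)$. Replacing $a$ by $a^{(m)}$ multiplies the weight (2) by
$$B=\prod_i\frac{[\xi_i+a_4+m\delta]}{[\xi_i+a_4]}.$$
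Taylor expansion gives
$$\log\big(BQ(c)^m\big)=\frac{m\delta}2\sum_i\big(\zeta(a_4+x_i)+\zeta(a_4-x_i)\big)+O(\varepsilon),$$
and the main term does not depend on $\sigma$. In the two-parameter case, $B=Q(c)=1$. Dividing Lemma 3 by $\prod_kP_x(z_k)$ therefore gives
$$\mathbb E\Big[(1+\varepsilon Y)\prod_{k=1}^mR(w_k)\Big]=C_m\sum_{\tau\in\{\pm1\}^m}\prod_k\varphi^{(m)}(\tau_kz_k)\prod_{j<k}\frac{[\tau_jz_j+\tau_kz_k+\delta]}{[\tau_jz_j+\tau_kz_k]}.\tag{11}$$
Here $Y$ is a bounded, centered random variable that depends on $m$ but not on the $w_k=b(z_k)$.

Place $w_k$ on the contour $\partial\mathcal D(\eta/4+k\eta/(4m))$. Each pair factor in (11) then equals
$$1+\delta\zeta(\tau_jz_j+\tau_kz_k)+O_*(\varepsilon^2).$$
So the sum in (11) is $\prod_kr(w_k)+O(\varepsilon)$ when $\eta$ is fixed. Evaluating (11) at $(c,\dots,c)$ by Cauchy's formula gives $C_m=r(c)^{-m}+O(\varepsilon)$.

For $w\in\mathcal D(\eta)$, define the functional $\Pi_wF=F(w)-\hat r(w)F(c)$. It annihilates $r$ and sends $R$ to $R(w)-\hat r(w)$. Cauchy's formula represents it by a measure of mass $O_*(1)$ on any of the contours above.

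Apply one such functional to each variable of (11). Expand each pair factor around $1$ and each $\varphi^{(m)}$ around $\varphi$. Each remainder is $O_*(\varepsilon)$ and involves at most two indices. If an index $k$ occurs in no remainder, summing over $\tau_k$ produces $r(w_k)$, and the term is annihilated. Every surviving term thus contains at least $m/2$ remainders. Hence, for $w_k\in\mathcal D(\eta)$,
$$\mathbb E\Big[(1+\varepsilon Y)\prod_k(R-\hat r)(w_k)\Big]=O_*(\varepsilon^{1/2})^m.\tag{12}$$
Take $m$ even, with half of the points equal to $w$ and half equal to $w^*$. This bounds $\|R(w)-\hat r(w)\|_m$. Another application of Cauchy's formula gives
$$\Big\|\sup_{\mathcal D(\eta)}|R-\hat r|\Big\|_m=O_*(\varepsilon^{1/2}).$$
Comparing with the deterministic lower bound for $|R|$ in (10), we obtain $1/\hat r=O_*(1)$.

By (1), $b'(z)=\mathrm{const}\cdot[2z]/[z\pm d]^2$. So $b'\varphi$ is regular at the branch points and at $z=\infty$, except that it is $O(w^2)$ as $w\to\infty$. Thus $v$ is a holomorphic vector field on $\mathcal D(\eta)$. The maximum principle for $v(w)/(w-w_1)^2$, with $w_1\in I$, gives the bound on $v$ in (a).

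**Step 3: two moments.** Put $Z=R/\hat r-1$. For $m=1$ the left side of (12) is exactly zero, so $\mathbb EZ=O_*(\varepsilon^{3/2})$. For $m=2$, use the identity
$$\sum_{\tau,\tau'}\varphi(\tau z)\varphi(\tau'z')\zeta(\tau z+\tau'z')=r(w)r(w')\big(V(z)\partial_z+V(z')\partial_{z'}\big)\log[z\pm z'].$$
Define
$$k(w,w')=\frac{v(w)-v(w')}{w-w'},\qquad K(w,w')=k(w,w')-k(w,c)-k(c,w')+k(c,c).$$
The kernel $K$ is invariant under Möbius changes of coordinate, so it is holomorphic on $\mathcal D(\eta)^2$. It vanishes when either argument is $c$.

By (1), the factor multiplying $r(w)r(w')$ in the identity equals $K(w,w')$, plus a function of $z$, plus a function of $z'$. The last two contributions are annihilated by $\Pi_w\otimes\Pi_{w'}$. Therefore
$$\mathbb E\,Z(w)Z(w')=\delta K(w,w')+O_*(\varepsilon^2).\tag{13}$$

Outside an event of probability smaller than every power of $\varepsilon$, we have $\sup_{\mathcal D(\eta)}|Z|\le1/2$. There $\log R-\log\hat r$ is the principal logarithm of $1+Z$, since both vanish at $c$. Using (10) on the exceptional event, we get, in every $L^m$,
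$$\log R=\log\hat r+Z-Z^2/2+O_*(\varepsilon^{3/2}).$$

Write $\mathcal P(H_y-H_x)(w)=\sum_i(\Phi_w(y_i)-\Phi_w(x_i))$, where $-\Phi_w'$ is the Poisson kernel pulled back by $b$. For $|w|\le e^{-\eta}$, the function $\Phi_w$ extends holomorphically to the $0.99\eta$-neighborhood of $I^+$, with derivatives $O_*(1)$. Expanding both $X$ and $\operatorname{Im}\log R$ to second order, using (8), gives
$$X=\frac1{\pi\theta}\operatorname{Im}\log R+\frac{(1+\theta)\varepsilon^2}8\sum_i\Phi_w''(x_i)+O_*(\varepsilon^2).$$
Consequently $\Delta=(\pi\theta)^{-1}\operatorname{Im}Z+O_*(\varepsilon)$ in every $L^m$, and
$$d_x(w)=\frac1{\pi\theta}\operatorname{Im}\Big(\log\hat r(w)-\frac\delta2K(w,w)\Big)+\frac{(1+\theta)\varepsilon^2}8\sum_i\Phi_w''(x_i)+O_*(\varepsilon^{3/2}).\tag{14}$$
This proves (a).

Now $\operatorname{Im}Z(w)=(Z(w)-Z(w^*))/2i$. By (13) and the reflection invariance of $v$, up to $O_*(\varepsilon^2)$,
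$$\mathbb E\operatorname{Im}Z(w)\operatorname{Im}Z(w')=-\frac\delta4\,\partial_v\log\frac{(w-w')(w^*-w'^*)}{(w-w'^*)(w^*-w')}=\pi\delta\,\partial_vG(w,w').$$
This proves (b).

**Step 4: proof of (c).** Let $L=L_{y,x}$. By (8), $wL'=O_*(\varepsilon^{-1/8})$ on the circles $|\log|w||=1.01\eta$. By (9), $wL'=O_*(\varepsilon^{-1})$ at distance $\eta/2$ from $I$.

Consider the annulus between these circles, with the $\eta/2$-neighborhood of $I$ removed. Seen from $\partial\mathcal D(0.95\eta)$, the boundary of this neighborhood has harmonic measure less than $1/8$. Indeed, from the long sides it is at most $0.06/0.51$, by the gambler's ruin formula. From the end caps it tends to zero with $\eta$, since the caps lie at a fixed distance from $I$. The two-constants theorem gives $wL'=O_*(\varepsilon^{-1/4})$ on $\partial\mathcal D(0.95\eta)$. Integrating along this curve, and using the maximum principle and $L(c)=0$, we get
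$$L=O_*(\varepsilon^{-1/4})\quad\text{on }\mathcal D(0.95\eta).$$

On $\partial\mathcal D(0.97\eta)$ we therefore have
$$\varphi_y(\pm z)=\varphi_x(\pm z)\Big(1\mp\frac\delta2\partial_zL+O_*(\varepsilon^{3/2})\Big).$$
It follows that
$$r_y/r_x=1-\delta v_xL'+O_*(\varepsilon^{3/2}),\qquad v_y-v_x=O_*(\varepsilon^{3/4}).$$
By the maximum principle, the first estimate extends to $\mathcal D(0.97\eta)$ and the second to the disc $|w|\le e^{-\eta}$. The function $v_xL'$ is real at $c$. So (8) gives
$$\operatorname{Im}\log\hat r_y-\operatorname{Im}\log\hat r_x=\pi\delta\,\partial_{v_x}u+O_*(\varepsilon^{3/2}).$$
The other two explicit terms of (14) change by $O_*(\varepsilon^{7/4})$. This holds because $K$ is linear in $v$, and because $\sum_i(\Phi''_w(y_i)-\Phi''_w(x_i))$ is a contour integral of $\Phi_w''\,dL$. Finally, $u+\varepsilon\partial_{v_x}u=u(w+\varepsilon v_x)+O_*(\varepsilon^{7/4})$.

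**Step 5: proof of (d).** A variance is nonnegative, so (b) with $w=w'$ gives
$$\operatorname{Re}v'(w)+\frac{2\operatorname{Re}(\bar wv(w))}{1-|w|^2}\le O_*(\varepsilon^{1/2}).$$
For $w=\varrho e^{i\alpha}$, the left side equals
$$(1-\varrho^2)\,\partial_\varrho\frac{\operatorname{Re}(e^{-i\alpha}v(w))}{1-\varrho^2}.$$
Integrate in $\varrho$, and use $v(0)=O(1)$, which is (a) with $\eta=\eta_1$. ∎

## 5. Proof of Theorem 1

Let $x^k$ be the configuration after $k$ steps, and let $\Delta_k$ be the centered increment of the next step. Put $u_k=\mathcal P(H_{x^k}-\mathbb EH_{x^k})$.

**Step 1: comparison with a martingale.** For any reachable $x$, Proposition 4(d) shows that $\psi(w)=w+\varepsilon v_x(w)$ satisfies
$$1-|\psi(w)|^2\ge(1-3C_0\varepsilon)(1-|w|^2)\qquad\text{when }1-|w|^2\ge\varepsilon^\gamma/2.\tag{15}$$
Define $D_k=\{1-|w|^2\ge\varepsilon^\gamma(1-3C_0\varepsilon)^{-k}\}$. Then $\psi(D_{k+1})\subset D_k$. The same is true for the larger discs defined with $\varepsilon^\gamma/2$.

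We choose deterministic reachable configurations $\bar x^k$ inductively. Given those with index below $k$, put $\psi_j=\mathrm{id}+\varepsilon v_{\bar x^j}$ and
$$\mathcal M_k(w)=\sum_{j<k}\Delta_j\big(\psi_{j+1}\circ\dots\circ\psi_{k-1}(w)\big).$$
The evaluation points are deterministic, so this is a sum of martingale differences. Burkholder's inequality, Proposition 4(a) and (15) give
$$\|\mathcal M_k(w)\|_m\le C_m(1-|w|)^{-C}\tag{16}$$
on the larger disc, uniformly in the choice of the $\bar x^j$. Since $\mathcal M_k$ is harmonic, $\|\sup_{D_k}|\mathcal M_k|\|_m=O(\varepsilon^{-1/100})$. Hence the event
$$\mathcal G_k=\Big\{\sup_{D_j}|\mathcal M_j|\le\varepsilon^{-1/10}\text{ for all }j\le k\Big\}$$
fails with probability smaller than every power of $\varepsilon$. Let $\bar x^k$ be the value of $x^k$ at some outcome in $\mathcal G_k$.

We claim that
$$\sup_{D_k}|u_k-\mathcal M_k|\le k\varepsilon^{4/3}\quad\text{on }\mathcal G_k.\tag{17}$$
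This is trivial for $k=0$. Assume it for $k$. On $\mathcal G_k$, Proposition 4(c) applies to $x=\bar x^k$ and $y=x^k$. It gives, on $D_{k+1}$,
$$u_k+d_{x^k}-u_k\circ\psi_k=e_k+O_*(\varepsilon^{3/2}),$$
where $e_k$ is deterministic. Off $\mathcal G_k$ all terms are $O(n)$. Since $\mathbb Eu_k=0$, taking expectations yields $e_k=\mathbb Ed_{x^k}+O_*(\varepsilon^{3/2})$. Therefore, on $\mathcal G_k$,
$$u_{k+1}=u_k+d_{x^k}-\mathbb Ed_{x^k}+\Delta_k=u_k\circ\psi_k+\Delta_k+O_*(\varepsilon^{3/2}).$$
Since $\mathcal M_{k+1}=\mathcal M_k\circ\psi_k+\Delta_k$, the claim follows.

Thus $\|u_k(w)-\mathcal M_k(w)\|_m=O(\varepsilon^{1/3})$ on $D_k$. Outside $D_k$ we have $|u_k|\le n\le C(1-|w|)^{-1/\gamma}$. Together with (16), this gives an integer $K_0$ such that
$$\|u_k(w)\|_m\le C_m(1-|w|)^{-(K_0-2)}\qquad\text{for all }w\in\mathbb D.\tag{18}$$

**Step 2: the limit shape.** Particles move at speed $1/2$ and are $\delta$-separated. So, along a subsequence, the mean empirical measures converge uniformly in time to a continuous family with $0\le\rho_t\le1$. By (17), $\delta u_k\to0$ locally uniformly on $\mathcal G_k$. Hence the empirical measures of $\bar x^k$, and those of $x^k$ on $\mathcal G_k$, have the same limit.

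Their functions $r$ and $v$ converge to those in (4). Since $\eta_0$ and $\eta$ can be arbitrarily small, Proposition 4 shows that $r_t$ has no zeros off $b(J_t)$. Off this arc, $v_t$ is a holomorphic vector field, continuous in $t$ and tangent to the circle.

By (8) and Proposition 4(a), locally uniformly in $b^{-1}(\mathbb D)$,
$$\mathbb E\,\partial_z\log(P_{x^{k+1}}/P_{x^k})=-\theta^{-1}\,\mathbb E\,\partial_z\log r_{x^k}+O(\varepsilon).$$
Multiplying by $\delta$ and summing gives (5).

For uniqueness, suppose two solutions agree at time $t_0$. On a small disc around a generic point $z$, and for $t$ close to $t_0$, the difference $D_t$ of their functions $M_t$ satisfies
$$D_t=\int_{t_0}^t\partial_z(B_sD_s)\,ds,$$
with $B_s$ bounded and holomorphic. Iterating $j$ times with Cauchy estimates gives $|D_t|\le C(Cj(t-t_0))^j/j!$ on the disc of half the radius. So $D_t=0$ there for small $t-t_0$, and everywhere by analytic continuation. Since $M_t$ determines $\rho_t$, part (a) follows.

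The inequality in Proposition 4(d) passes to $v_t$. It keeps solutions of the equation in (b) inside $\mathbb D$ as $s$ decreases from $t$ to $0$. Uniqueness for ordinary differential equations gives univalence, and Fatou's theorem gives the boundary values. This proves (b).

**Step 3: the Gaussian limit.** The compositions $\psi_j\circ\dots\circ\psi_{k-1}$ are Euler approximations to $\Omega_{j\varepsilon,k\varepsilon}$, and the error tends to zero locally uniformly. Consider a finite linear combination of values $\mathcal M_{\lfloor t/\varepsilon\rfloor}(w)$. The fourth moments of its increments sum to $O(\varepsilon)$. By Proposition 4(b) and (c), the sum of its conditional variances converges in probability to a constant.

The martingale central limit theorem now shows that the variables $\sqrt{\pi\theta}\,u_{\lfloor t/\varepsilon\rfloor}(w)$ converge jointly to centered Gaussians. By (18), all moments converge too. For $s\le t$, the limiting covariance is
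$$\int_0^s(\partial_{v_\tau}G)(\Omega_{\tau,s}w,\Omega_{\tau,t}w')\,d\tau=G(\Omega_{0,s}w,\Omega_{0,t}w')-G(w,\Omega_{s,t}w').\tag{19}$$

**Step 4: test functions.** Transport $h_t$ to the circle. Its $j$-th Fourier coefficient is $\varrho^{-|j|}$ times that of its Poisson integral on $|w|=\varrho$. Taking $\varrho=1/2$ gives joint convergence in moments of finitely many coefficients. Taking $1-\varrho=1/(|j|+2)$ in (18) bounds the $L^m$ norm of the $j$-th coefficient by $C_m(1+|j|)^{K_0-2}$, uniformly in $\varepsilon$ and $t$.

The coefficients of a $C^{K_0}$ function are $O(|j|^{-K_0})$, so the tails of the pairing are uniformly small. After a smooth cutoff near $J_t$, this proves convergence for all $C^{K_0}$ test functions. Dominated convergence of moments allows integration in time.

It remains to identify the covariance. Let $\Psi:\mathbb D\to U\subset\mathbb D$ be a conformal bijection, and let $G_U$ be the Green function of $U$, extended by zero. The standard formula for $G_U$ in terms of harmonic measure reads
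$$\mathcal P\big[G(\Psi(\cdot),q)\big](w)=G(\Psi w,q)-G_U(\Psi w,q),\qquad |q|\le1.$$
It includes $q\in\partial U$, since all boundary points of a simply connected domain are regular.

Put $U_t=\Omega_{0,t}(\mathbb D)$, so that $U_t\subset U_s$ for $s\le t$. Apply the formula to the nonnegative kernel $G(\Omega_{0,s}\omega,\Omega_{0,t}\omega')$ on the product of two circles, first in $\omega'$ and then in $\omega$. In the first application the correction vanishes, because the boundary value $\Omega_{0,s}\omega$ is not in $U_t$. In the second, the correction is
$$G_{U_s}(\Omega_{0,s}w,\Omega_{0,t}w')=G(w,\Omega_{s,t}w').$$
So this kernel is integrable and its double Poisson integral is (19). It is therefore the limiting covariance kernel. Test functions supported off $b(J_t)$ eventually pair to zero with $h_t$, so the integrals may be restricted to $J_s\times J_t$. ∎

## 6. Proof of Theorem 2

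### Part (a)

With $a_j=a_j(0)$, the ranges of $2x$, $x-a_4(t)$ and $x+a_4(t)$ on $\mathsf H$ are the horizontal segments
$$R_0=[l+a_2,\,u-a_1],\qquad R_-=[l-a_4,\,T-a_1-a_4],\qquad R_+=[a_2+a_4-T,\,u+a_4].$$
By hypothesis, $[\cdot]$ is nonzero on each, and so has constant argument on each. Using $a_3(t)+a_4(t)=T-t$, we see that for $(t,x)\in\mathsf H$:

- $x-a_1(t)$ and $x+a_2(t)$ lie in $R_0$;
- $x+a_3(t)$ and $-a_1(t)-a_4(t)$ lie in $R_-$;
- $x-a_3(t)$ and $a_2(t)+a_4(t)$ lie in $R_+$.

Each segment has length at least $T+\nu$, the initial distance between the walls. If $[\cdot]$ has a nonzero real zero, at least one segment has imaginary part in $\pi\mathbb Z$, and so lies on a line of periodically spaced zeros. Hence
$$[s]\ne0\quad\text{for }0<s\le T+\nu.\tag{20}$$
This proves (A3) for $t<T$.

For small $\varepsilon$, all pair factors in (2) are now nonnegative. Strictly between the walls, every factor of
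$$\frac{A_a(x)}{A_a(-x)}=\frac{-[x+a_1]}{[x-a_2]}\cdot\frac{[x+a_2]}{[x-a_1]}\cdot\frac{[x+a_3]}{[x-a_4]}\cdot\frac{[x+a_4]}{[x-a_3]}$$
is positive. A move through a wall has weight zero. So all nonzero weights in (2) have the same argument.

Before the terminal time, some gap between neighboring particles, or between a particle and a wall, is not minimal. Moving all particles toward that gap has nonzero weight. This proves (A1) and (A2).

For $\theta=1$, the product of the pair factors is the ratio of $\prod_{i<j}[x_i\pm x_j]$ at consecutive times, so it telescopes. Suppose that a particle at $(t-\varepsilon,x)$ goes up and then down, instead of down and then up. The weight of the trajectory is multiplied by
$$\frac{A_{a(t-\varepsilon)}(x)\,A_{a(t)}(-x-\varepsilon/2)}{A_{a(t-\varepsilon)}(-x)\,A_{a(t)}(x-\varepsilon/2)}=\frac{\mathsf w(t,x-\varepsilon/2)}{\mathsf w(t,x+\varepsilon/2)},$$
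since the factors containing $a_1,a_2,a_3$ cancel. This is the change in the tiling weight (6). Such flips connect all tilings, so the two measures agree.

### Part (b)

We have
$$f=-e^{-M}\prod_j\frac{[z-a_j]}{[z+a_j]},\qquad r^2=-\frac{\prod_j[z\pm a_j]}{[2z]^2}\,\big(f+2+f^{-1}\big).$$
So (5) becomes the complex Burgers equation
$$(\partial_t-V\partial_z)\log f=2\zeta(z-a_4(t))+2\zeta(z+a_4(t))-2\zeta(2z).\tag{21}$$

Put
$$p_1=z+t/2,\qquad p_2=-z+t/2,\qquad p_3=a_4(0)-t,\qquad \lambda_{t,z}(p)=\prod_j[p-p_j].$$
In the two-parameter case $p_3$ is omitted. The functions $\lambda_{t,z}$ span a three-dimensional space $\mathcal V$. In the elliptic case, it is the space of theta functions of order three whose zeros sum to $a_4(0)$. In the other cases this follows by expanding the product. We use three facts.

1. By (1), $\lambda_{t,z}/[z\pm d]$ is affine in $w=b(z)$. For fixed $t$, these functions span a plane $N_t$, whose lines are parametrized by $w$.
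2. If $b(z)\ne c$, then $\partial_t\lambda_{t,z}\notin N_t$. Indeed, all elements of $N_t$ vanish at $p_3$, whereas $(\partial_t\lambda)(p_3)$ is a nonzero multiple of $[a_4(t)\pm z]$. In the two-parameter case, use $2\lambda=\cosh(2p-t)-\cosh2z$ or its trigonometric version.
3. The involution $\mu^*(p)=\overline{\mu(p^*)}$ sends $\lambda_{t,z}$ to $\pm\lambda_{t,z^*}$, with a fixed sign. Call a subspace *real* if it is invariant under this involution. Then $N_t$ is real, and its real lines are those with $|w|=1$.

For $w=b(z)\in\mathbb D$, define the plane
$$W(t,w)=\operatorname{span}\big(\lambda_{t,z},\ (\partial_t-V_t\partial_z)\lambda_{t,z}\big).$$
Writing $V_t\partial_z=v_t\partial_w$ and using facts 1 and 2, we see that $W(t,w)$ is holomorphic in $w$, including at branch values, and that it differs from $N_t$. It is not real. Otherwise it would contain both $\lambda_{t,z}$ and $\lambda_{t,z^*}$, and so would equal $N_t$.

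*The plane $W$ is constant along characteristics.* Let dots denote total time derivatives along a characteristic. Then
$$\dot p_1=\frac1{1+f},\qquad\dot p_2=\frac f{1+f},\qquad\dot p_3=-1,$$
and $f\ne0,\infty$ over $\mathbb D$. Away from branch points, differentiating the product gives, for $i=1,2$,
$$\dot\lambda(p_i)=-\dot p_i\,\lambda'(p_i),\qquad\frac{\ddot\lambda(p_i)}{\dot\lambda(p_i)}=\frac{\ddot p_i}{\dot p_i}-2\sum_{j\ne i}\dot p_j\,\zeta(p_i-p_j).$$
Equality of the two ratios is exactly (21). So $\ddot\lambda$ minus a multiple of $\dot\lambda$ vanishes at $p_1$ and $p_2$, and is therefore a multiple of $\lambda$. Thus $W$ is constant. On a compact time interval, the characteristics that meet branch points start from finitely many smooth curves, so the assertion extends to them by continuity.

The plane $W(t,w)$ is the kernel of the functional
$$\mu\longmapsto f_t(z)\frac{\mu(p_1)}{\lambda'(p_1)}-\frac{\mu(p_2)}{\lambda'(p_2)}.$$
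Applying this functional to $\mu=\lambda_{t+s,z'}$ gives (7).

### Part (c)

For $w\in\mathbb D$, let $g_t(w)$ be the parameter of the line $W(0,w)\cap N_t$. This is well defined because $N_t$ is real and $W(0,w)$ is not. It is meromorphic in $w$ and real-analytic in $t$, including at $t=T$.

Let $t_*(w)$ be the first $t\in[0,T]$ with $|g_t(w)|=1$, and put $t_*(w)=\infty$ if there is none. For $t<\min(t_*,T)$, the curve $g_t(w)$ is the characteristic starting at $w$. Hence, for $t<T$, we have $U_t=\{t_*>t\}$, and $g_t=\Omega_{0,t}^{-1}$ on $U_t$.

**Hitting points are liquid.** Suppose $t=t_*(w_0)<T$. Off $b(J_t)$, the field $v$ is regular and tangent to the circle, so a characteristic cannot reach the circle there. Thus $g_t(w_0)=b(x)$ with $x\in J_t$. Write locally $z_s(w)=b^{-1}(g_s(w))$.

The plane $W(0,w_0)$ is spanned by $\lambda_{t,x}$ and $(\partial_t+\dot z\,\partial_z)\lambda_{t,x}$. It is not real, so $\dot z$ is not real. The crossing is therefore transversal. It follows that $t_*$ is real-analytic near $w_0$, and that $U_s=\{\operatorname{Im}z_s>y_0\}$ near $w_0$ for $s$ near $t$.

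Since $g_t$ is injective on $U_t$, we have $z_t'(w_0)\ne0$. Otherwise, points just above $x$ would have several preimages in $U_t$. So $\Omega_{0,s}\circ b$ extends analytically to a neighborhood of $(t,x)$. There $V=-\dot z$ is not real, $\partial_t\Omega=V\partial_x\Omega$, and $\partial_x\Omega\ne0$. Thus $(t,x)$ is an interior point of $\mathcal L$, we have $\Omega(t,x)=w_0$, and $\Omega$ is a local diffeomorphism at $(t,x)$.

**Liquid points are hitting points.** First suppose that $0<t<T$ and that $\Omega(t,x)=w_0$ exists and lies in $\mathbb D$. Then $g_t(w_0)=b(x)$, so $t_*(w_0)\le t$. The function $t_*$ is continuous at $w_0$ and exceeds $t$ on $U_t$. Hence $t_*(w_0)=t$, and $(t,x)$ is a hitting point. In particular, $|\Omega|=1$ wherever it exists outside $\mathcal L$.

Now let $(t,x)\in\mathcal L$. As $y\downarrow0$, the plane $W(t,b(x+iy))$ tends to a non-real plane, whose only real line is $\mathbb C\lambda_{t,x}$. By fact 2, this line is not in $N_s$ for $s<t$ close to $t$. So the limiting plane meets $N_s$ in a non-real line. This means that $\Omega_{s,t}(b(x+iy))$ converges to a point of $\mathbb D$. Hence $\Omega(t,x)\in\mathbb D$, and the previous paragraph applies.

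We have shown that $\Omega$ is a real-analytic diffeomorphism from the open set $\mathcal L$ onto the open set $\{t_*<T\}$.

**Surjectivity.** As $t\uparrow T$, the distance between the walls tends to $\nu$. So $\rho_t$ tends to the indicator of $[a_2(T),-a_1(T)]$. For this density,
$$e^{M}=\frac{[z-a_1][z-a_2]}{[z+a_1][z+a_2]}.\tag{22}$$
Since $a_3(T)=-a_4(T)$, we get $f_T\equiv-1$. Thus $r_t\to0$ locally uniformly in $\mathbb D$, while $b'\varphi_T$ has no zeros there. Hence
$$v_t=b'\varphi_t/r_t-b'/2\to\infty$$
locally uniformly in $\mathbb D$. But $\partial_tg_t(w)$ is bounded if $g_t(w)$ stays in $\mathbb D$ throughout $[0,T]$. Therefore $t_*\le T$ everywhere.

The set $\mathcal B=\{t_*=T\}$ is closed in $\mathbb D$. Suppose it has a boundary point $w_0\in\mathbb D$. Then $g_T(w_0)$ is a limit of hitting points whose times tend to $T$, so it lies in $b(J_T)$. The crossing at time $T$ is transversal, by the argument above. Since $t_*\le T$, we must have $|g_T|\ge1$ near $w_0$. By the open mapping theorem, $g_T$ is constant. Then $t_*=T$ near $w_0$, a contradiction. So $\mathcal B$ is empty or equals $\mathbb D$.

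Suppose $\mathcal B=\mathbb D$. Then $g_T$ is a constant $b(x_*)$. Let $\chi=1-\rho_0$ between the initial walls and $\chi=0$ outside. By (7) and the computation in (22),
$$\exp\int\big(\zeta(z-s)+\zeta(z+s)\big)\chi(s)\,ds=\frac{[(z+T/2)\pm x_*]}{[(z-T/2)\pm x_*]},$$
where the right side is $1$ if $x_*=\infty$. For $z$ near $J_0$, the only singularity of the integrand is at $s=z$, by (20) and the absence of zeros on $R_0$. The left side has multiplicative jump $e^{-2\pi i\chi}$ across $\ell$, whereas the right side is meromorphic. So near $J_0$, the function $\chi$ takes the values $0$ and $1$, and it jumps only at zeros or poles of the right side.

There are at most four such points modulo $\Lambda$, in opposite pairs, so at most two lie in $J_0$. By hypothesis, $\chi$ is not the indicator of one interval. It must then consist of two intervals attached to the walls and separated by a gap of length $\nu$. The ends of this gap are a pole and a zero, with pole minus zero equal to $-\nu$. On the right side, a pole and a zero that are not opposite differ by $T$ modulo $\Lambda$. So $T+\nu\in\Lambda$, contradicting (20).

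Hence $\mathcal B$ is empty and $\Omega(\mathcal L)=\mathbb D$. ∎

## References

[A] A. Ahn, *Global universality of Macdonald plane partitions*, Ann. Inst. Henri Poincaré Probab. Stat. 56 (2020); arXiv:1809.02698.

[B] D. Betea, *Elliptically distributed lozenge tilings of a hexagon*, SIGMA 14 (2018), 032; arXiv:1110.4176.

[BG] A. Borodin, V. Gorin, *General β-Jacobi corners process and the Gaussian free field*, Comm. Pure Appl. Math. 68 (2015); arXiv:1305.3627.

[BGG] G. Borot, V. Gorin, A. Guionnet, *Macroscopic asymptotics in discrete beta-ensembles and random tilings*, arXiv:2601.16377.

[BGR] A. Borodin, V. Gorin, E. Rains, *q-Distributions on boxed plane partitions*, Selecta Math. 16 (2010); arXiv:0905.0679.

[DDL] M. Duits, E. Duse, W. Liu, *Lozenge tilings of a hexagon and q-Racah ensembles*, arXiv:2311.13407.

[DK] E. Dimitrov, A. Knizel, *Global asymptotics for β-Krawtchouk corners processes via multi-level loop equations*, arXiv:2403.17895.

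[GH] V. Gorin, J. Huang, *Dynamical loop equation*, Ann. Probab. 52 (2024); arXiv:2205.15785.

[H1] J. Huang, *β-Nonintersecting Poisson random walks: law of large numbers and central limit theorems*, Int. Math. Res. Not. (2021).

[H2] J. Huang, *Height fluctuation for lozenge tilings of polygons*, arXiv:2609.04789.

[HN] H. Hedenmalm, P. Nieminen, *The Gaussian free field and Hadamard's variational formula*, Probab. Theory Related Fields 159 (2014).

[HXX] J. Huang, S. Xu, Y. Xu, *Dynamical edge universality and the Airy$_\beta$ line ensemble*, arXiv:2611.25364.

[KMN] Y. Komori, Y. Masuda, M. Noumi, *Duality transformation formulas for multiple elliptic hypergeometric series of type BC*, arXiv:1410.6921.

[OR] A. Okounkov, E. Rains, *Noncommutative geometry and Painlevé equations*, arXiv:1404.5938.

[P] L. Petrov, *Asymptotics of uniformly random lozenge tilings of polygons. Gaussian free field*, Ann. Probab. 43 (2015); arXiv:1206.5123.

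[R] E. Rains, *Transformations of elliptic hypergeometric integrals*, Ann. of Math. 171 (2010); arXiv:math/0309252.

[S] M. Schlosser, *Elliptic enumeration of nonintersecting lattice paths*, J. Combin. Theory Ser. A 114 (2007).
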